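# The closure of the set of elastodynamic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all dynamic responses that arise as limits of heterogeneous linearly elastic or viscoelastic bodies, in every dimension $d\ge2$. The only constraints are causality, reciprocity and passivity, together with two inertial constraints when the density is prescribed. Lossless mixtures of two isotropic phases reach every such limit. We also characterize the operator-norm closure of the Neumann-to-Dirichlet maps. Consequences include the planar case of the static closure theorem of Camar-Eddine and Seppecher, and arbitrarily accurate broadband elastic cloaks made of ordinary isotropic materials. Finally, we characterize exactly the responses of finite networks of springs, masses and dashpots.

## 1. Introduction

### 1.1 Previous results

Camar-Eddine and Seppecher [CS] found all macroscopic *static* behaviours of three-dimensional elastic materials. Every nonnegative lower semicontinuous quadratic functional that vanishes on rigid motions is a Mosco limit of ordinary elastic energies. Milton and Seppecher [MS] named the corresponding characterization for elastodynamics, along with acoustics and electrodynamics, as their "ultimate goal".

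The dynamic characterizations known to me concern only discrete networks:

- damped networks at a single frequency [MS];
- undamped networks at all frequencies, by Guevara Vasquez, Milton and Onofrei [GMO], who present this as a first step towards the continuum problem and leave damping open;
- networks with Rayleigh damping [GG].

This paper solves the continuum problem for time-invariant media, and the network problem with arbitrary dashpots between nodes.

### 1.2 Setting

Let $d\ge2$, and let $\Omega\subset\mathbb R^d$ be a bounded connected Lipschitz open set. Fields are $\mathbb R^d$-valued. Spaces are real, and are complexified when needed. Write $e(u)$ for the symmetric gradient, $\mathcal R$ for the infinitesimal rigid motions, and $D=\dim\mathcal R$. Put
$$H=L^2(\Omega)\oplus L^2(\partial\Omega),\qquad Tu=(u,u|_{\partial\Omega}).$$
The map $T:H^1(\Omega)\to H$ is compact.

A *density* is a measurable function $\rho$ bounded between two positive constants. We write $\|u\|_\rho^2=\int_\Omega\rho|u|^2$.

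A *medium* consists of a density and a stiffness tensor $C(x,s)$ acting on symmetric matrices. The tensor is holomorphic in the Laplace variable $s$ for $\operatorname{Re}s>0$, with values in $L^\infty(\Omega)$. It is real and symmetric for $s>0$, and
$$\operatorname{Re}\big(s^{-1}C(x,s)\xi:\bar\xi\big)\ge c_s|\xi|^2\quad\text{for some }c_s>0 .$$
This includes anisotropic elasticity, Kelvin–Voigt solids and materials with memory. The medium is *elastic* if $C$ does not depend on $s$.

Fix any positive definite elasticity tensor $C_0$, for example an isotropic one. A *two-phase medium* is an elastic medium whose stiffness takes only two values, both positive multiples of $C_0$.

Given a load $f=(f_\Omega,f_\partial)\in H$, the problem
$$s^2\rho u-\operatorname{div}(Ce(u))=f_\Omega\ \text{ in }\Omega,\qquad (Ce(u))n=f_\partial\ \text{ on }\partial\Omega$$
has a unique solution for $\operatorname{Re}s>0$, by Korn's inequality and the Lax–Milgram lemma. The *response* of the medium is $G(s)f=Tu$. Its boundary-to-boundary block $\Lambda(s)$ is the Neumann-to-Dirichlet map.

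**Definition.** A function $G(s)$ with values in the bounded operators on a separable Hilbert space is *admissible* if it satisfies:

- *causality:* $G$ is holomorphic in $\operatorname{Re}s>0$;
- *reciprocity:* $G(s)$ is real and self-adjoint for $s>0$;
- *passivity:* $\operatorname{Re}\langle sG(s)f,f\rangle\ge0$ for all $f$ and $\operatorname{Re}s>0$.

### 1.3 New results

**Theorem 1 (closure).** Let $\rho$ be a density.

**(i)** A function $G$ is the pointwise limit, in the weak operator topology, of a sequence of responses of media with density $\rho$ if and only if it is admissible and, for $s>0$,
$$G(s)(\rho r,0)=s^{-2}Tr\qquad(r\in\mathcal R),\tag{1}$$
$$\langle G(s)(\rho g,0),(\rho g,0)\rangle\le s^{-2}\|g\|_\rho^2\qquad(g\in L^2(\Omega)).\tag{2}$$

**(ii)** Let $\Lambda_\rho=\sum_{j\le D}r_j|_{\partial\Omega}\otimes r_j|_{\partial\Omega}$, where $(r_j)$ is a $\rho$-orthonormal basis of $\mathcal R$. A function $\Lambda$ is the pointwise limit, in operator norm, of Neumann-to-Dirichlet maps of media with density $\rho$ if and only if $\Lambda(s)-s^{-2}\Lambda_\rho$ is admissible and compact-valued.

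**(iii)** If the density is not prescribed, every admissible $G$ on $H$ lies in the closure of the set of responses for the strong operator topology.

In all three cases the approximating media can be taken two-phase, with convergence locally uniform in $\operatorname{Re}s>0$.

Condition (1) is the balance of linear and angular momentum. Condition (2) says that the body is no more compliant than free particles of the same density. The operator $\Lambda_\rho$ depends only on the total mass, the centre of mass and the inertia tensor. Weak convergence is the usual homogenization setting, in which loads do not vary on the microscale and displacements are observed through averages.

Theorem 1 rests on the fact that frequencies, mode shapes and boundary values of modes can be prescribed independently. *Modal data* for $\rho$ consist of numbers
$$0=\lambda_1=\dots=\lambda_D\le\lambda_{D+1}\le\dots\le\lambda_N$$
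and vectors $\Phi_j=(\varphi_j,\psi_j)\in H$. We require only that the $\varphi_j$ are $\rho$-orthonormal and that $\Phi_j\in T\mathcal R$ for $j\le D$. Their response is
$$G(s)=\sum_{j=1}^N\frac{\Phi_j\otimes\Phi_j}{s^2+\lambda_j}.\tag{3}$$

**Theorem 2 (synthesis of modes).** For any modal data there are two-phase stiffness fields $C_n$ with the following properties.

**(a)** With density $\rho$, the responses converge strongly to (3), and their boundary blocks converge in norm. Both convergences are locally uniform in $\operatorname{Re}s>0$.

**(b)** There are open sets $U_n$ with $|U_n|\to0$ and numbers $\tau_n\in(0,1)$ such that the following holds for the density $\rho_n$ equal to $\tau_n\rho$ on $U_n$ and to $\rho$ elsewhere. The first $N$ eigenvalues of the free body tend to $\lambda_1,\dots,\lambda_N$, and the next one tends to infinity. Moreover, with $\Theta_n=(\rho_n/\rho)^{1/2}\oplus I$, the responses $G_n$ satisfy
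$$\|\Theta_nG_n(s)\Theta_n-G(s)\|\to0$$
locally uniformly on $\{s\in\mathbb C:s^2\ne-\lambda_j\text{ for all }j\}$. This includes the nonresonant real frequencies $s=i\omega$.

For the Laplacian, the prescription of finitely many eigenvalues goes back to Colin de Verdière [CdV].

**Corollary 3 (static closure in every dimension).** Every lower semicontinuous quadratic functional $L^2(\Omega)\to[0,\infty]$ that vanishes on $\mathcal R$ is a Mosco limit of two-phase elastic energies.

For $d=3$ this recovers the theorem of [CS]. To my knowledge the case $d=2$ is new.

**Corollary 4 (cloaking with ordinary materials).** Let a bounded connected Lipschitz domain $\Omega_0$ be filled with any elastic medium, with Neumann-to-Dirichlet map $\Lambda_0$. Let $K\subset\Omega_0$ be a compact cavity such that $\Omega=\Omega_0\setminus K$ is connected and Lipschitz. Let $F$ be a compact set of real frequencies that are not resonances of the free body $\Omega_0$, and let $\delta>0$. Then there is a two-phase medium in $\Omega$, traction-free on $\partial K$, whose Neumann-to-Dirichlet map on $\partial\Omega_0$ satisfies
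$$\|\Lambda(i\omega)-\Lambda_0(i\omega)\|_{L^2(\partial\Omega_0)\to L^2(\partial\Omega_0)}\le\delta\qquad(\omega\in F).$$

Elastic cloaks obtained by changes of variables require Willis media or non-symmetric stress [MBW, HL, CDGH], and there are obstructions to exact transformation cloaking [YG]. The cloak in Corollary 4 can be isotropic.

The last result concerns finite networks in $\mathbb R^d$, $d=2,3$, with $n$ terminals. Nodes carry nonnegative masses. Pairs of nodes are joined by axial springs and dashpots, which may cross. The response $W(s)$ is the $nd\times nd$ matrix mapping terminal displacements to terminal forces.

**Theorem 5 (damped networks).** A rational matrix $W(s)$ is the response of such a network if and only if:

1. $s^{-2}W(s)$ is admissible, that is, $W(s)/s$ is symmetric and positive real;
2. $s^{-2}W(s)\to\operatorname{diag}(m_1I_d,\dots,m_nI_d)$ as $s\to\infty$, for some $m_i\ge0$;
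3. $r\cdot W(s)r=O(s^2)$ as $s\downarrow0$, for every rigid motion $r$ of the terminals.

The interior nodes can be placed in any neighbourhood of the convex hull of the terminals.

As in [CS], the theory is linear and the contrast between the phases is unbounded. No convergence rates are claimed.

**Method.** Passing through a discrete network is the strategy of [CS]. Here we fill almost all of the body with nearly rigid balls. A truss in the gaps imposes an arbitrary energy on their motions, and a thin elastic collar connects them to the boundary. A dilation argument then reduces every admissible response to modal data.

## 2. Admissible responses

**Lemma 6.** If $G$ is admissible, there are a separable real Hilbert space $\mathcal K$, a bounded operator $J$ into $\mathcal K$, and a self-adjoint operator $0\le Z\le I$ on $\mathcal K$, such that
$$G(s)=J^*(I-Z+s^2Z)^{-1}J.\tag{4}$$
In particular,
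$$\|G(s)\|\le c(s)\|G(1)\|,\qquad c(s)=\max_{0\le z\le1}|1-z+s^2z|^{-1}.\tag{5}$$

*Proof.* Cauer's form of the Herglotz theorem [Ca] writes each scalar positive real function uniquely as
$$s\Big(c+\int_{[0,\infty)}\frac{d\nu(\lambda)}{s^2+\lambda}\Big),\qquad c\ge0,\quad\nu\ge0,\quad\int\frac{d\nu}{1+\lambda}<\infty .$$
Apply this to $s\langle G(s)f,f\rangle$ for real $f$, and substitute $z=1/(1+\lambda)$. We get
$$\langle G(s)f,f\rangle=\int_{[0,1]}\frac{d\mu_f(z)}{1-z+s^2z}$$
with a unique positive measure $\mu_f$, of mass $\langle G(1)f,f\rangle$. By uniqueness $\mu_f$ is quadratic in $f$, so it defines a bounded positive operator measure. Naimark's dilation theorem writes this measure as $J^*E(\cdot)J$ with $E$ projection-valued. Take $Z=\int z\,dE$. ∎

This is the familiar representation of a dissipative system as part of a conservative one; compare [FS].

On $\operatorname{Re}s=1$ we have $c(s)\le|s|$. So for loads that are smooth and compactly supported in time, Laplace inversion and dominated convergence turn the limits in Theorem 1(i) and (ii) into convergence of the motions at every time.

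**Finite approximations.** Let $P_\ell\uparrow I$ be finite-rank orthogonal projections on $\mathcal K$, and put
$$Z_\ell=P_\ell\big(Z+(I-Z)/\ell\big)P_\ell .$$
On the range of $P_\ell$, choose an orthonormal eigenbasis $(x_j)$ of $Z_\ell$. Its eigenvalues $z_j$ lie in $(0,1]$, and
$$G^{(\ell)}(s):=J^*P_\ell(I-Z_\ell+s^2Z_\ell)^{-1}P_\ell J=\sum_j\frac{\Phi_j\otimes\Phi_j}{s^2+\lambda_j},\tag{6}$$
where $\Phi_j=z_j^{-1/2}J^*x_j$ and $\lambda_j=z_j^{-1}-1$. Since $Z_\ell\to Z$ strongly, $G^{(\ell)}\to G$ strongly and locally uniformly in $s$. If $G(1)=J^*J$ is compact, then $J$ is compact and the convergence is in norm.

## 3. Trusses in a connected open set

Let $B_1,\dots,B_m$ be open balls with disjoint closures, and let $U$ be a connected open set disjoint from them. Call $x\in\partial B_j$ *exposed* if $U$ coincides near $x$ with the exterior of $\overline B_j$. Assume that each ball has an exposed point.

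A *truss* has finitely many nodes and bars. A node is either a *free node* in $U$ or an *anchor* at an exposed point. A bar is a nondegenerate segment joining a free node to another node. It lies in $U$, except that it may end at an anchor, transversally to the sphere.

Given $r=(r_1,\dots,r_m)\in\mathcal R^m$, an anchor $x\in\partial B_j$ has displacement $u_x=r_j(x)$. Let bar $b$ have ends $x_b,y_b$, unit direction $\nu_b$ and stiffness $\kappa_b>0$. The energy of the truss is
$$Q(r)=\min\sum_b\kappa_b\big((u_{y_b}-u_{x_b})\cdot\nu_b\big)^2,$$
where the minimum is over the displacements of the free nodes. The truss is *embedded* if distinct nodes have distinct positions and bars meet only at common end nodes. Put $|r|^2=\sum_j\|r_j-r_1\|^2$, for any Euclidean norm on $\mathcal R$.

**Lemma 7.** Let $Q_0\ge0$ be a quadratic form on $\mathcal R^m$ that vanishes when $r_1=\dots=r_m$. For every $\gamma>0$ there is an embedded truss with
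$$Q_0(r)\le Q(r)\le Q_0(r)+\gamma|r|^2 .$$

*Proof.* All these forms are invariant under a common rigid motion, so we work on $X=\{r:r_1=0\}$. At first we allow bars to overlap and nodes to coincide.

A *linkage* is a truss built from anchors by adding free nodes one at a time, each joined to $d$ earlier nodes in linearly independent directions. (This is Henneberg's vertex addition.) If no bar changes length, the displacement of each node is a uniquely determined linear function of $r\in X$. Disjoint unions of linkages are linkages. Let $\mathcal L(y)$ be the set of linear maps $X\to\mathbb R^d$ that occur as the displacement of a node at $y\in U$ in some linkage.

*Step 1: starting nodes.* Near an exposed point of $B_j$ there is a nonempty open set $O_j\subset U$ whose points can be joined to $d$ anchors on $B_j$ in independent directions. Thus $r\mapsto r_j(y)$ belongs to $\mathcal L(y)$ for $y\in O_j$. In particular $0\in\mathcal L(y)$ on $O_1$.

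If $0\in\mathcal L(y)$ on a nonempty open subset of a ball contained in $U$, one more vertex addition gives the same on the whole ball. By connectedness, motionless nodes are available everywhere in $U$.

*Step 2: linkages produce every linear functional.* For $\nu\ne0$ put $\mathcal G(y,\nu)=\{\nu\cdot A:A\in\mathcal L(y)\}\subset X^*$. There are two rules.

- (α) If the segment $[y,y']\subset U$ is parallel to $\nu$, then $\mathcal G(y,\nu)=\mathcal G(y',\nu)$. Indeed, join a new node at one end to the given node at the other end and to $d-1$ motionless nodes.
- (β) If $\nu_1,\dots,\nu_d$ is a basis and $g_i\in\mathcal G(y,\nu_i)$, then some $A\in\mathcal L(y)$ has $\nu_i\cdot A=g_i$ for all $i$. Indeed, use (α) to move each $g_i$ to $y+t\nu_i$, with $t$ small, and join these $d$ nodes to a new node at $y$.

Let $\nu,\nu'$ be independent, $g\in\mathcal G(y,\nu)$ and $c\in\mathbb R$. Apply (β) to a basis beginning with $\nu,\ \nu'-c\nu$ and to the functionals $g,0,\dots,0$. This gives $cg\in\mathcal G(y,\nu')$.

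Since $d\ge2$, the set $\mathcal G(y,\nu)$ is therefore independent of $\nu$ and closed under scalar multiplication. By (α) and connectedness it is independent of $y$. By (β), evaluated in the direction $\nu_1+\nu_2$, it is closed under addition. It contains the functionals $r\mapsto\nu\cdot r_j(y)$ for $y\in O_j$, which span $X^*$. Hence it equals $X^*$.

*Step 3: the energy.* Write $Q_0+\frac\gamma2|\cdot|^2=\sum_ig_i^2$ with $g_i\in X^*$. For each $i$, take a node at some $y$ whose displacement in a unit direction $\nu$ is $g_i$. Take a motionless node at $y+t\nu$ in a separate linkage, and join the two by a bar of stiffness one. Give all linkage bars stiffness $\kappa$.

For fixed $r$, the elongations $\epsilon$ of the linkage bars are coordinates for the displacements of the free nodes. So, for a fixed matrix $L$,
$$Q(r)=\min_\epsilon\big(\kappa|\epsilon|^2+|g(r)+L\epsilon|^2\big)\longrightarrow\sum_ig_i(r)^2\qquad(\kappa\to\infty).$$
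Fix $\kappa$ so large that the required inequalities are strict on $X\setminus\{0\}$.

*Step 4: embedding.* The energy is positive definite in the free displacements, so $Q$ depends continuously on the node positions. Move the nodes slightly into general position, keeping the anchors on their spheres. We arrange that no three nodes are collinear. If $d\ge3$, we also arrange that no four are coplanar, and then the truss is embedded.

If $d=2$, we arrange that each crossing lies on exactly two bars, and we insert a free node there, as in the virtual crossings of [MS]. A bar of length $L_b$ is cut into pieces, and a piece of length $L'$ receives stiffness $\kappa_bL_b/L'$. At a crossing, the components of the displacement along the two bars are independent variables. Minimizing over them gives the series law on each bar separately, so $Q$ is unchanged. ∎

## 4. From trusses to continua

Fix modal data, and consider the compact ellipsoid
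$$\mathcal E=\Big\{\sum_jc_j\Phi_j:\ \sum_j(1+\lambda_j)c_j^2\le1\Big\}\subset H .$$
For $S\subset\Omega$ put $T_Su=(1_Su,u|_{\partial\Omega})$.

We use the following elementary fact. If $A$ is a coercive self-adjoint operator and $T'$ is bounded, then the ellipsoid $\{T'u:\langle Au,u\rangle\le1\}$ has support function $\langle T'A^{-1}T'^*f,f\rangle^{1/2}$. Hence Hausdorff convergence of such ellipsoids is equivalent to norm convergence of the operators $T'A^{-1}T'^*$. The support function of $\mathcal E$ is $h(f)=\langle G(1)f,f\rangle^{1/2}$.

**Proposition 8.** For every $\delta>0$ there are a two-phase energy $E(u)=\int_\Omega Ce(u):e(u)$ and an open set $U\Subset\Omega$ with $|U|\le\delta$ such that, with $S=\Omega\setminus U$:

- **(A)** If $u\in H^1(\Omega)$ and $E(u)+\|1_Su\|_\rho^2\le1$, then $\operatorname{dist}(T_Su,\mathcal E)\le\delta$.
- **(B)** Every point of $\mathcal E$ is within $\delta$ of some $Tu$ with $E(u)+\|u\|_\rho^2\le1$.

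*Proof.* The images under $T$ of smooth fields are dense in $H$. By approximation and Gram–Schmidt, we may assume that $\Phi_j=Tv_j$ with $v_j\in C^\infty(\mathbb R^d)$, and that $v_j\in\mathcal R$ for $j\le D$. Put
$$V=\operatorname{span}(v_j),\qquad k\Big(\sum c_jv_j\Big)=\sum\lambda_jc_j^2,\qquad V_1=\{v\in V:k(v)+\|v\|_\rho^2\le1\}.$$
Then $\mathcal E=TV_1$, and $k$ vanishes on $\mathcal R$. It suffices to obtain errors $O(\delta)$. We will choose, in this order, a collar, a family of balls, a truss and a thickness $\varepsilon$.

### Step 0. A material of intermediate stiffness

The two phases will be $\varepsilon C_0$ and $aC_0$, where $a=\varepsilon^{1-d}$.

Let $P(\nu)$ be the orthogonal projection onto $C_0^{1/2}\{\operatorname{sym}(q\otimes\nu):q\in\mathbb R^d\}$. Let $\bar P$ be its average over three pairwise nonparallel directions. A nonzero quadratic form cannot have three nonproportional linear factors, so the three ranges intersect trivially. Thus $\|\bar P\|<1$.

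Consider the sequential laminate in these directions, with equal lamination weights, core $\varepsilon C_0$, and matrix $aC_0$ of volume fraction $\theta$. By the Francfort–Murat formula ([FM]; see also [Al, Ch. 2]), its effective tensor is $C^*_\varepsilon=C_0^{1/2}XC_0^{1/2}$, where
$$(1-\theta)(X-a)^{-1}=(\varepsilon-a)^{-1}+\theta\bar P/a .$$
The choice $\theta=1/(a-\varepsilon)$ gives $X=(1+\varepsilon-\bar P)(1-\bar P/a)^{-1}$. Hence
$$c_1\le C_\varepsilon^*\le c_2$$
for small $\varepsilon$, with positive constants independent of $\varepsilon$. We use $C^*_\varepsilon$ as a third material, and remove it in Step 6.

### Step 1. The collar

Let $\Omega'\Subset\Omega$ be smooth, open and connected, and put $\Gamma=\Omega\setminus\overline{\Omega'}$. Let $\mathcal E_1$ be the set of $Tu$ for which $u\in H^1(\Omega)$ agrees on $\Omega'$ with some $v\in V$ and
$$k(v)+c_1\int_\Gamma|e(u)|^2+\|u\|_\rho^2\le1 .$$

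Let $\Omega'$ run through an exhaustion of $\Omega$, and take any such pair $(u,v)$ at each stage. The $v$ are bounded, since $V$ is finite-dimensional. By Korn's inequality the fields $u-v$ are bounded in $H^1(\Omega)$. They vanish on $\Omega'$, so they tend weakly to zero, and $T(u-v)\to0$. Every limit point of the $v$ lies in $V_1$.

We may therefore fix $\Omega'$ so that:

- $\mathcal E_1$ lies within $\delta$ of $\mathcal E$;
- restriction to $\Omega'$ is injective on $V$;
- $c_2\int_\Gamma|e(v)|^2\le\delta$ for $v\in V_1$.

### Step 2. The balls and the truss

For small $\eta>0$ take a maximal $5\eta$-separated subset of $\partial\Omega'$. Call the balls of radius $\eta$ about these points *pads*. By Vitali's theorem, add finitely many balls of radius at most $\eta$, compactly contained in $\Omega'$, so that all the closed balls are disjoint and
$$U=\Omega'\setminus\bigcup_{j=1}^m\overline B_j\quad\text{has}\quad|U|\le\eta .$$
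Here $B_1,\dots,B_m$ lists both kinds of ball. Let $p_j$ be their centres, and put $S=\Omega\setminus U$.

Each ball has exposed points. The set $U$ is connected, because a path in $\Omega'$ can be rerouted around each ball. For a pad, the rerouting takes place in $\Omega'\cap\{\eta<|x-p_j|<2\eta\}$, which for small $\eta$ is a slightly deformed half-shell.

For $v\in V$ define rigid motions
$$\Pi_jv(x)=v(p_j)+\operatorname{skew}\nabla v(p_j)\,(x-p_j).$$
Then $|\Pi_jv-v|\lesssim\eta\|v\|_\rho$ on $B(p_j,2\eta)$. In this step, implied constants are independent of $\eta$. Define
$$Q_0(r)=\min_{v\in V}\Big(k(v)+\eta^{-1}\sum_j\|r_j-\Pi_jv\|^2_{L^2(\Omega)}\Big).$$
This form vanishes when all $r_j$ agree, and $Q_0(\Pi v)\le k(v)$. By Lemma 7 there is an embedded truss in $U$ with
$$Q\ge Q_0,\qquad Q(\Pi v)\le k(v)+\delta\quad(v\in V_1).\tag{7}$$

Let $\mathcal E_2$ be the set of $T_Su$ for which $u\in L^2(S)$, $u|_\Gamma\in H^1(\Gamma)$, $u=r_j\in\mathcal R$ on each $B_j$, and
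$$Q(r)+c_1\int_\Gamma|e(u)|^2+\|1_Su\|_\rho^2\le1 .$$

*Claim: for small $\eta$, the set $\mathcal E_2$ lies within $\delta$ of $\mathcal E_1$.*

Take such fields $u_\eta$ with $\eta\to0$, and let $v_\eta$ attain the minimum in $Q_0(r)$. On the union of the balls,
$$|u_\eta-v_\eta|\lesssim\eta^{1/2}+\eta\|v_\eta\|_\rho .\tag{8}$$
The balls cover $\Omega'$ up to measure $\eta$, so
$$\|v_\eta\|_\rho\lesssim\|v_\eta\|_{L^2(\Omega')}\lesssim1+\eta^{1/2}\|v_\eta\|_\rho .$$
Thus, along a subsequence, $v_\eta\to v$ in $V$ and $1_Su_\eta\to v$ in $L^2(\Omega')$. By Korn's inequality on $\Gamma$, we may also assume $u_\eta\rightharpoonup w$ in $H^1(\Gamma)$. The traces then converge strongly in $L^2(\partial\Gamma)$.

The pads enlarged fivefold cover $\partial\Omega'$. Hence, for some $c>0$,
$$\liminf_{\eta\to0}\int_{\partial\Omega'\cap\,\text{pads}}g\ \ge\ c\int_{\partial\Omega'}g$$
for continuous $g\ge0$, and by density for integrable $g\ge0$. Take $g=|w-v|^2$. The left side vanishes by (8) and the convergence of the traces. So $w=v$ on $\partial\Omega'$.

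The fields $v$ and $w$ therefore glue to some $u\in H^1(\Omega)$, and $T_Su_\eta\to Tu$. Since $k(v_\eta)\le Q(r)$, lower semicontinuity gives $Tu\in\mathcal E_1$. This proves the claim.

We also need trial fields. For each pad choose a smooth cutoff $\zeta_j$, equal to one on $B_j$ and supported in $B(p_j,2\eta)$, with $|\nabla\zeta_j|\lesssim1/\eta$. The field
$$v+\sum_{\text{pads}}\zeta_j(\Pi_jv-v)$$
differs from $v\in V_1$ by $O(\eta^{1/2})$ in $H^1(\Omega)$, because the correction has bounded gradient and a support of volume $O(\eta)$. Using further cutoffs inside $\Omega'$, change it to $\Pi_jv$ on each remaining ball, leaving it unchanged on the rest of $S$. Call the result $\hat v$. It is linear in $v$.

Fix $\eta\le\delta$ so small that the claim holds and, for $v\in V_1$,
$$\hat v=\Pi_jv\text{ on }B_j,\qquad \|T_S\hat v-Tv\|\le\delta,\qquad c_2\int_\Gamma|e(\hat v)|^2\le2\delta .\tag{9}$$

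### Step 3. Thickening the truss

From now on the geometry is fixed, and implied constants are independent of $\varepsilon$. Limits of thin elastic frames of this kind are well known (see [AS]); we prove what we need.

For a bar $b$ of length $L_b$ put
$$Y_b=\min\{C_0\xi:\xi\ :\ \xi=\xi^T,\ \nu_b\cdot\xi\nu_b=1\},$$
and let $\xi_b$ be a minimizer. Replace the bar by a circular cylinder whose cross-section has $(d-1)$-volume $\varepsilon^{d-1}\kappa_bL_b/Y_b$. At each node $x$ place a *joint* $J_x=B(x,\sigma\varepsilon)$, with $\sigma$ fixed so that the joints are wider than all the cylinders. For small $\varepsilon$, the cylinders and joints lie in $\Omega'$.

Let $\Sigma$ be the union of the balls $B_j$, the cylinders and the joints. Set
$$C=\varepsilon^{1-d}C_0\ \text{ on }\Sigma,\qquad C=C_\varepsilon^*\ \text{ on }\Gamma\setminus\Sigma,\qquad C=\varepsilon C_0\ \text{ elsewhere}.$$
Let $E$ be the corresponding energy.

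### Step 4. Proof of (A)

Let $\varepsilon\to0$, and let $u=u_\varepsilon$ satisfy $E(u)+\|1_Su\|_\rho^2\le1$. Then $\int_\Sigma|e(u)|^2\lesssim\varepsilon^{d-1}$. By Korn's inequality there are bounded $r_j^\varepsilon\in\mathcal R$ with
$$\|u-r_j^\varepsilon\|_{H^1(B_j)}\lesssim\varepsilon^{(d-1)/2}.\tag{10}$$

On a joint, the rescaled Korn and trace inequalities give $R_x\in\mathcal R$ with the following property. The mean of $|u-R_x|^2$ over $J_x$, and over the end face of each cylinder at $x$, is
$$\lesssim\varepsilon^{2-d}\int_{J_x}|e(u)|^2\lesssim\varepsilon .$$
Each such face is centred at $x$. So the mean of $u$ over it is $R_x(x)+O(\varepsilon^{1/2})$.

If $x$ is an anchor on $B_j$, then $J_x\cap B_j$ contains a ball $J'$ of radius $\sigma\varepsilon/2$. Use (10) and the Sobolev embedding into $L^p$ with $p=4d/(2d-3)$. The mean of $|u-r_j^\varepsilon|$ over $J'$ is
$$\lesssim\varepsilon^{-d/p+(d-1)/2}=\varepsilon^{1/4}.$$
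The same bound follows for the mean of $|R_x-r_j^\varepsilon|$. Since $R_x-r_j^\varepsilon$ is affine, rescaling gives $|R_x(x)-r_j^\varepsilon(x)|\lesssim\varepsilon^{1/4}$.

Put $u_x=R_x(x)$ at free nodes and $u_x=r_j^\varepsilon(x)$ at anchors. Let $m_b(t)$, $0\le t\le L_b$, be the mean of $u\cdot\nu_b$ over the cross-section at axial position $t$. Then $m_b'$ is the cross-sectional mean of $\nu_b\cdot e(u)\nu_b$. By the definition of $Y_b$ and Jensen's inequality, the energy in the part $t_1<t<t_2$ of the cylinder is at least
$$\kappa_bL_b\int_{t_1}^{t_2}|m_b'|^2\,dt\ \ge\ \kappa_b\big(m_b(t_2)-m_b(t_1)\big)^2 .$$
In particular $m_b'$ is bounded in $L^2$. Therefore
$$(u_{y_b}-u_{x_b})\cdot\nu_b=m_b(L_b-\sqrt\varepsilon)-m_b(\sqrt\varepsilon)+O(\varepsilon^{1/4}),$$
and both sides are bounded.

Because the truss is embedded, the shortened cylinders $\sqrt\varepsilon<t<L_b-\sqrt\varepsilon$ are disjoint for small $\varepsilon$. Summing over the bars gives
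$$Q(r^\varepsilon)\le\int_{\Omega'}Ce(u):e(u)+O(\varepsilon^{1/4}).$$
On $\Gamma$ we have $C\ge c_1$. Along a subsequence, $r^\varepsilon$ converges and $u$ converges weakly in $H^1(\Gamma)$. By (10) and lower semicontinuity, $T_Su$ then converges strongly to a point of $\mathcal E_2$.

Hence, for small $\varepsilon$, every such $T_Su$ is within $\delta$ of $\mathcal E_2$, and so within $3\delta$ of $\mathcal E$.

### Step 5. Proof of (B)

For $v\in V_1$ we construct a trial field that does not depend on $\varepsilon$. Take nodal displacements $u_x$ attaining $Q(\Pi v)$. At a free node let $R_x$ be the translation by $u_x$. At an anchor on $B_j$ let $R_x=\Pi_jv$. Fix $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$ and $\int\beta^2\le1+\delta$.

Consider a bar from $x$ to $y=x+L\nu$, dropping the index $b$. Put
$$\Delta=(u_y-u_x)\cdot\nu,\qquad\alpha(t)=\Delta\,\beta(t/L)/L .$$
The axial component of a rigid motion is constant along the bar. So there is a smooth $g:[0,L]\to\mathbb R^d$ with $g'\cdot\nu=\alpha$ that equals $R_x(x+t\nu)$ near $t=0$ and $R_y(x+t\nu)$ near $t=L$.

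The vector $g'-\alpha\xi\nu$ is orthogonal to $\nu$. So there is a smooth skew matrix $A(t)$ with $A\nu=g'-\alpha\xi\nu$. By a partition of unity we may take $A=\nabla R_x$ near $0$ and $A=\nabla R_y$ near $L$. For small $z\perp\nu$ define
$$w(x+t\nu+z)=g(t)+\big(\alpha(t)\xi+A(t)\big)z .$$
This field equals $R_x$ near $x$ and $R_y$ near $y$. On the axis $\nabla w=\alpha\xi+A$, so $e(w)=\alpha\xi+O(|z|)$. As $\varepsilon\to0$, its energy in the cylinder tends to
$$\kappa L\int_0^L\alpha^2\,dt\le(1+\delta)\kappa\Delta^2 .$$

Together with $w=R_x$ near each node, these formulas define a smooth field on a neighbourhood of the truss. If the neighbourhood is small, it meets $S$ only in the closed balls near the anchors, where $w=\hat v$.

Let $\zeta$ be a cutoff supported in this neighbourhood and equal to one near the truss. Let $\zeta'$ be a cutoff equal to one on $S$. Put
$$u=\zeta w+(1-\zeta)\zeta'\hat v .$$
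Then $u=\hat v$ on $S$. By shrinking the supports of $\zeta$ and $\zeta'$ towards the truss and $S$, we obtain $\|u\|_{L^2(U)}\le\delta$. All conditions imposed on $u_x$, $g$ and $A$ are linear in $v$. Choosing these for a basis of $V$, and using common cutoffs, makes the estimates uniform on $V_1$.

For small $\varepsilon$, the field $u$ has no strain in the balls or the joints. Its energy in the soft phase is $O(\varepsilon)$. By (7) and (9),
$$\limsup_{\varepsilon\to0}E(u)\le(1+\delta)(k(v)+\delta)+2\delta,\qquad\|Tu-Tv\|\le2\delta .$$
Dividing $u$ by a factor $1+O(\delta)$ proves (B).

### Step 6. Return to two phases

Fix $\varepsilon$. Replace $C_\varepsilon^*$ by finer and finer two-phase microstructures realizing it. The resulting fields $H$-converge to $C$. So the solutions of the Neumann problems with zeroth-order coefficient $\rho$, or $1_S\rho$, converge weakly in $H^1(\Omega)$ for each load [Al, Ch. 1]. Since $T$ and $T_S$ are compact, the corresponding operators on $H$ converge in norm. The ellipsoids in (A) and (B) therefore converge in Hausdorff distance, and both properties persist. ∎

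## 5. Proof of Theorem 2

Apply Proposition 8 with $\delta_n\to0$, obtaining $E_n,U_n,S_n$. Let $M=\rho\oplus0$ act on $H$, and put $\mu=s^2-1$.

We first reduce to $s=1$. Suppose $F(s)=T'(A+\mu T'^*MT')^{-1}T'^*$ with $A$ invertible. Then
$$F(s)=F(1)\big(I+\mu MF(1)\big)^{-1},\tag{11}$$
and the two inverses exist for the same $s$. This applies to elastic responses with density $\rho$. It applies to $\Theta_nG_n\Theta_n$, with $T'=\Theta_nT$. It also applies to (3), because $\langle M\Phi_i,\Phi_j\rangle=\delta_{ij}$.

**Part (b).** By Korn's inequality we can choose $\tau_n$ so small that
$$\tau_n\|u\|^2_{L^2(\Omega)}\le\delta_n^2\big(E_n(u)+\|1_{S_n}u\|_\rho^2\big)\qquad(u\in H^1(\Omega)).$$
Consider the ellipsoid $\{\Theta_nTu:E_n(u)+\|u\|^2_{\rho_n}\le1\}$. By (A) it lies within $2\delta_n$ of $\mathcal E$. By (B), every point of $\mathcal E$ is within $o(1)$ of it, since $\rho_n\le\rho$ and the contractions $\Theta_n$ tend to $I$ uniformly on the compact set $\mathcal E$.

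Thus $F_n:=\Theta_nG_n(1)\Theta_n\to G(1)$ in norm. Formula (11) extends the convergence to the stated set of $s$.

The nonzero eigenvalues of $M^{1/2}F_nM^{1/2}$ are the numbers $(1+\lambda)^{-1}$, where $\lambda$ runs through the eigenvalues of the body. Those of the norm limit are $(1+\lambda_j)^{-1}$ for $j\le N$. This gives the spectral assertion.

**Part (a).** Now let $G_n$ be the response with density $\rho$, and put $h_n(f)=\langle G_n(1)f,f\rangle^{1/2}$. By (A) and (B),
$$|h_n(f)-h(f)|\le\delta_n\|f\|+\|\rho^{-1/2}1_{U_n}f_\Omega\|_{L^2}.\tag{12}$$
In particular the $G_n(1)$ are uniformly bounded.

Suppose that $f_n\rightharpoonup f$ and $1_{U_n}(f_n)_\Omega\to0$ in $L^2$. We claim that $G_n(1)f_n\to G(1)f$ strongly. Weak convergence follows from (12) by polarization, and also $h_n(f_n)\to h(f)$.

Write $G_n(1)f_n=Tu_n$ and $q_n=\|1_{U_n}u_n\|_\rho^2$. Then
$$E_n(u_n)+\|1_{S_n}u_n\|_\rho^2=h_n(f_n)^2-q_n .$$
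By (A), the sequence $T_{S_n}u_n$ is precompact, and
$$h_n(f_n)^2-o(1)=\langle f_n,T_{S_n}u_n\rangle\le\big(h_n(f_n)^2-q_n\big)^{1/2}\big(h(f)+o(1)\big).$$
If $h(f)>0$, this forces $q_n\to0$. If $h(f)=0$, then $q_n\le h_n(f_n)^2\to0$. So $Tu_n$ is precompact, which proves the claim.

Taking $f_n=f$ gives $G_n(1)\to G(1)$ strongly. Taking weakly convergent boundary loads gives norm convergence on the subspace $0\oplus L^2(\partial\Omega)$. Finally, (11) implies
$$G_n(s)-G(s)=\big(I-\mu G_n(s)M\big)\big(G_n(1)-G(1)\big)\big(I-\mu MG(s)\big).$$
The first factor is locally uniformly bounded, by (5). The range of $MG(s)$ lies in a fixed finite-dimensional space. So both convergences extend locally uniformly to $\operatorname{Re}s>0$. ∎

## 6. Proof of Theorem 1 and the corollaries

### Necessity

The response of a medium is holomorphic and reciprocal. Testing the equation with $\bar u$ gives passivity:
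$$\operatorname{Re}\langle sG(s)f,f\rangle=|s|^2\operatorname{Re}\Big(s^{-1}\!\int_\Omega Ce(u):e(\bar u)+s\|u\|_\rho^2\Big)\ge0 .$$
The load $(\rho r,0)$ has solution $r/s^2$, which is (1). For $s>0$,
$$\langle G(s)f,f\rangle=\sup_u\Big(2\langle f,Tu\rangle-\int_\Omega Ce(u):e(u)-s^2\|u\|_\rho^2\Big),$$
and dropping the strain term gives (2).

The problem decouples on $\mathcal R$ and its $\rho$-orthogonal complement in $H^1(\Omega)$. The first part contributes $s^{-2}\Lambda_\rho$ to $\Lambda$. The second contributes a compact-valued function, which is admissible by the same computation.

All these conditions pass to the limits in (i) and (ii). Holomorphy of the limit follows from the uniform boundedness principle, (5) and Vitali's theorem.

### Sufficiency in (i)

Represent $G$ by (4). Let $r_1,\dots,r_D$ be a $\rho$-orthonormal basis of $\mathcal R$, and put $x_j=J(\rho r_j,0)$.

By (1) at $s=1$, the $x_j$ are orthonormal and $J^*x_j=Tr_j$. By (1) at $s^2=2$, we have $\langle(I+Z)^{-1}x_j,x_j\rangle=\frac12$. Since $Z\le I$, this forces $Zx_j=x_j$.

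For $x\in\mathcal K$ and $g\in L^2(\Omega)$, the Cauchy–Schwarz inequality and (2) give
$$|\langle(\rho g,0),J^*x\rangle|^2\le s^{-2}\|g\|_\rho^2\,\langle(I-Z+s^2Z)x,x\rangle .$$
Letting $s\to\infty$ yields
$$\|(J^*x)_\Omega\|_\rho^2\le\langle Zx,x\rangle .\tag{13}$$

Form the approximations (6), with $x_1,\dots,x_D$ in the range of every $P_\ell$. These vectors can be taken as the first eigenvectors of $Z_\ell$. Then $\Phi_j=Tr_j$ and $\lambda_j=0$ for $j\le D$.

Write $\Phi_j=(\varphi_j,\psi_j)$. Since $P_\ell ZP_\ell\le Z_\ell$, (13) shows that the Gram matrix $\mathsf g=(\langle\varphi_i,\varphi_j\rangle_\rho)$ satisfies $\mathsf g\le I$. Its first $D$ diagonal entries equal one. So the first $D$ rows and columns of $(I-\mathsf g)^{1/2}$ vanish.

We supply the missing kinetic energy by motions that are invisible on average, in the spirit of the hidden masses of [MW]. Choose a $\rho$-orthonormal sequence $(w_i)$ that is $\rho$-orthogonal to all the $\varphi_j$, and put
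$$\varphi_j^{(n)}=\varphi_j+\sum_i\big((I-\mathsf g)^{1/2}\big)_{ji}\,w_{n+i}.$$
These fields are $\rho$-orthonormal, equal $r_j$ for $j\le D$, and converge weakly to $\varphi_j$. So $(\varphi_j^{(n)},\psi_j)$ and $\lambda_j$ are modal data. Their responses converge weakly to $G^{(\ell)}$ and have the same boundary block as $G^{(\ell)}$. By Theorem 2(a), each of them is a limit of two-phase responses with density $\rho$.

It remains to extract a single sequence. At $s=1$, all the approximants are nonnegative operators. Their bulk blocks have norm at most $\|1/\rho\|_\infty$, and their boundary blocks may be taken of norm at most $\|J\|^2+1$. By (5) they form a locally uniformly bounded family. Locally uniform weak convergence is metrizable on such a family, so a diagonal sequence converges to $G$.

### Sufficiency in (ii)

By (6), the function $\Lambda-s^{-2}\Lambda_\rho$ is a locally uniform norm limit of finite sums $\sum_j\psi_j\otimes\psi_j/(s^2+\lambda_j)$. Pair the $\psi_j$ with any $\rho$-orthonormal fields $\varphi_j$ that are $\rho$-orthogonal to $\mathcal R$. Add the rigid modes and apply Theorem 2(a).

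### Part (iii)

By (6) it suffices to treat a finite sum of the form (3) with arbitrary $\Phi_j=(\varphi_j,\psi_j)$ and $\lambda_j\ge0$. After a small change, all $\varphi_j$ vanish on some ball $O\subset\Omega$.

Choose $\gamma>0$ so small that $\mathsf g=(\gamma\int\varphi_i\cdot\varphi_j)\le I$. Choose $w_j\in L^2(O)$, orthogonal to $\mathcal R$ and with Gram matrix $I-\mathsf g$. Let $\rho_t=t$ on $O$ and $\rho_t=\gamma$ elsewhere. Then the fields $\varphi_j+t^{-1/2}w_j$ are $\rho_t$-orthonormal.

As $t\to\infty$, a $\rho_t$-orthonormal basis of $\mathcal R$ is uniformly $O(t^{-1/2})$, and so are its $\rho_t$-inner products with these fields. Apply Gram–Schmidt, starting with the rigid motions, and keep the $\psi_j$ and $\lambda_j$. This gives modal data for $\rho_t$ whose responses converge to the given sum in norm, locally uniformly in $\operatorname{Re}s>0$. Theorem 2(a) completes the proof. ∎

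### Proof of Corollary 3

For the given functional $\mathcal F$, let $Rf$ minimize $\mathcal F(u)+\|u-f\|_{L^2}^2$. Then $R$ is self-adjoint, $0\le R\le I$, and $R$ is the identity on $\mathcal R$.

Compress $R$ to increasing finite-dimensional subspaces that contain $\mathcal R$ and have dense union. The compressions converge strongly to $R$. Each has the form $\sum_j\varphi_j\otimes\varphi_j/(1+\lambda_j)$, which is the bulk block at $s=1$ of a modal response with $\rho=1$.

By Theorem 2(a) and a diagonal argument, $R$ is a strong limit of the corresponding operators for two-phase energies. For nonnegative lower semicontinuous quadratic functionals, strong convergence of these resolvents is equivalent to Mosco convergence [At, Ch. 3]. ∎

### Proof of Corollary 4

Let $\rho_0$ be the density of the reference body. Expanding in its normalized eigenfunctions, with traces $\psi_j$, gives
$$\Lambda_0(s)=s^{-2}\Lambda_{\rho_0}+\sum_{j>D}\frac{\psi_j\otimes\psi_j}{s^2+\lambda_j}.$$
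The eigenfunctions divided by $(1+\lambda_j)^{1/2}$ form an orthonormal basis of $H^1(\Omega_0)$ for the energy inner product. Since the trace is compact, the series converges in norm, uniformly for $s\in iF$. Truncate it with error at most $\delta/2$.

Choose a constant density $\rho$ on $\Omega$ so large that $\rho\int_\Omega|r|^2\ge\int_{\Omega_0}\rho_0|r|^2$ for all $r\in\mathcal R$. We have
$$\langle\Lambda_\rho g,g\rangle=\sup_{r\in\mathcal R\setminus\{0\}}\frac{\langle g,r\rangle^2}{\|r\|_\rho^2}.$$
So the compression of $\Lambda_\rho$ to $L^2(\partial\Omega_0)$ is at most $\Lambda_{\rho_0}$. The difference is a finite sum of terms $\psi\otimes\psi$, which we treat as additional modes with $\lambda=0$.

Extend all the nonrigid boundary fields by zero on $\partial K$, and pair them with $\rho$-orthonormal fields orthogonal to $\mathcal R$. The truncated series is now the $\partial\Omega_0$ block of a modal response on $\Omega$, with no poles in $iF$. Apply Theorem 2(b). ∎

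## 7. Proof of Theorem 5

Let $\mathsf K,\mathsf C,\mathsf M\ge0$ be the stiffness, damping and mass forms of a network. Interior displacements annihilated by all three are uncoupled and can be discarded. Then $W$ is the Schur complement of $\mathsf K+s\mathsf C+s^2\mathsf M$ on the terminals. For $s>0$,
$$u\cdot W(s)u=\min_w\,(\mathsf K+s\mathsf C+s^2\mathsf M)[u,w].\tag{14}$$

**Necessity.** Schur complementation preserves symmetry and positive realness, which gives condition 1. In (14), the terminal mass term is a lower bound and $w=0$ gives an upper bound. Dividing by $s^2$ gives condition 2. Extending a rigid motion to the interior nodes gives condition 3.

**Sufficiency.** We use two published results.

- *Static synthesis* [GMO, Theorem 1]. Every nonnegative quadratic form in the displacements of finitely many points that vanishes on rigid motions is the response of a spring network. Its interior nodes can lie in any neighbourhood of the convex hull of the points, and can avoid any finite set. The same statement holds with dashpots in place of springs.
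- *Reciprocal passive synthesis* [AV]. Every rational symmetric positive real matrix is the admittance of a finite network of positive resistors, inductors and capacitors, and ideal transformers.

Put $W_1=W-s^2\operatorname{diag}(m_iI_d)$. Removing the pole at infinity preserves positive realness, so $W_1/s$ is the admittance of such an electrical network.

In that network, the port and element voltages are confined to a real linear subspace by Kirchhoff's voltage law and the transformer relations. The currents are orthogonal to this subspace, by Tellegen's theorem. For $s>0$, this says that the element voltages $v_e$ minimize $\sum_ey_e(s)v_e^2$ for given port voltages $u$. Each element admittance $y_e(s)$ is a positive multiple of $s^{-1}$, $1$ or $s$. Parametrizing the subspace by $(u,w)$ gives nonnegative forms with
$$u\cdot W_1(s)u=\min_w\,(\hat K+s\hat C+s^2\hat M)[u,w].\tag{15}$$
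We must turn the abstract variables $w$ into displacements of nodes.

*Normal form.* By condition 2, $\min_w\hat M[u,w]=0$ for every $u$. Shift $w$ by a linear function of $u$ and change coordinates, so that
$$w=(w',w'')\in\mathbb R^{p'}\times\mathbb R^{p''},\qquad\hat M=|w'|^2 .$$
For $s\le1$, (15) gives $s\min_w(\hat K+\hat C)[r,w]\le r\cdot W_1(s)r$. By condition 3 this minimum is zero for $r\in\mathcal R$. So there is a linear map $r\mapsto(w'(r),w''(r))$ such that both $\hat K$ and $\hat C$ vanish at $(r,w'(r),w''(r))$.

*Nodes with mass.* Near the terminals, add a set of new nodes that affinely spans $\mathbb R^d$, each of mass $m$. Take enough of them that their displacement space $X'$ has dimension at least $D+p'$. Give $X'$ the squared norm $m|q'|^2$, and regard $\mathcal R$ as a subspace of it.

For large $m$, the map $L_0:r\mapsto w'(r)$ is a contraction. Choose $P:\mathcal R^\perp\to\mathbb R^{p'}$ with $PP^*=I$. Define $L'=L_0$ on $\mathcal R$, and $L'=(I-L_0L_0^*)^{1/2}P$ on $\mathcal R^\perp$. Then $L'L'^*=I$, so
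$$\min\{m|q'|^2:L'q'=w'\}=|w'|^2.\tag{16}$$

*Massless nodes.* Add another sufficiently large affinely spanning set of nodes, without mass, with displacements $q''$. Choose a linear surjection $L''$ onto $\mathbb R^{p''}$ with $L''r=w''(r)$ for $r\in\mathcal R$.

*Assembly.* The forms $\hat K[u,L'q',L''q'']$ and $\hat C[u,L'q',L''q'']$ are nonnegative and vanish on rigid motions of all the nodes. By static synthesis, realize the first with springs and the second with dashpots, using disjoint sets of further massless nodes. By (14), (15) and (16), the resulting network has response $W_1$ for $s>0$, and hence identically. Adding the masses $m_i$ at the terminals gives $W$. ∎
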